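# Asymptotic enumeration of maps with prescribed face degrees in large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit asymptotic equivalent for the number of maps with prescribed bounded face degrees when the genus tends to infinity. The formula is uniform from arbitrarily slowly growing genus to genus proportional to the size. It holds for degrees of any parity, for bipartite maps, and for tight maps, that is, for Norbury's lattice counts. In particular we obtain the asymptotic numbers of rooted triangulations and of rooted maps in high genus.

## 1. Introduction

Tutte's slicings formula [25] counts planar maps with prescribed even face degrees. Bouttier, Guitter and Miermont [6] extended it to arbitrary degrees and to *tight* maps, which have no vertex of degree one. The numbers of tight maps are Norbury's lattice counts $N_{g,n}$ on the moduli space of curves [24]. The method of [6] is restricted to genus zero. We treat the same counting problems when $g\to\infty$.

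**Previous results.**

- In fixed genus, asymptotics go back to Bender and Canfield [4]; see also [3, 9, 11].
- In growing genus, equivalents are known for maps with one face [2, 10] and for triangulations with logarithmically many vertices [12].
- For genus proportional to the size $n$, Budzinski and Louf [7] counted triangulations up to a factor $e^{o(n)}$. For bipartite maps with prescribed degrees, they left even this precision as a conjecture [8]. Limits of consecutive ratios are obtained in [7, 8, 22].
- An equivalent for triangulations was announced in the conference paper [13]. Its power of $n$ disagrees with Corollary 2 below.
- Uniform equivalents are known for $\psi$-class intersection numbers [1, 16] and Weil–Petersson volumes [26].

### Results

Fix a finite set $D$ of positive integers with $\max D\ge3$. We consider three cases:

- *odd*: $D$ contains an odd integer;
- *even*: all elements of $D$ are even;
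- *bipartite*: all elements of $D$ are even, and only bipartite maps are counted.

Put $\varepsilon=0$ to count all such maps, and $\varepsilon=1$ to count only the tight ones. Let $a_g(\mathbf n)$ be the number of these connected oriented maps of genus $g$ with $n_d$ faces of degree $d\in D$, each weighted by $1/|\mathrm{Aut}|$. They have $n=\sum n_d$ faces and $v=2-2g+\sum(d/2-1)n_d$ vertices. The number of rooted maps is $a_g(\mathbf n)\sum dn_d$. In the tight odd and even cases, $a_g(\mathbf n)\prod n_d!$ is Norbury's number $N_{g,n}$.

For $\mathbf q\in(0,\infty)^D$ put
$$f(x)=-\sum_{d\in D}q_d\,[y^d]\log(1-xy+\varepsilon y^2).$$
Thus $f=\sum q_dx^d/d$ when $\varepsilon=0$. Given $R,S$ and a polynomial $h$, write $x=S+\sqrt R(z+z^{-1})$. Define numbers $h_k$ and a polynomial $M_h$ by
$$h(x)=\sum_kh_kz^k,\qquad M_h(x)=\sum_{k\ge1}h_k\frac{z^k-z^{-k}}{\sqrt R\,(z-z^{-1})}.$$
Let $R,S$ be the power series in $\mathbf q$ solving the planar equations
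$$R=t+\sqrt R\,(f')_1,\qquad S=(f')_0 \tag{1}$$
at $t=1$. Put $M=1-M_{f'}$, $b=S+2\sqrt R$ and $\sigma(x)=(x-S)^2-4R$.

Let $\mathcal Q$ be the set of $\mathbf q$ at which $R,S$ converge and $M(b)>0$. For $\mathbf q\in\mathcal Q$, the polynomial $M$ has a unique zero $x_0>b$. Write $x_0=S+2\sqrt R\cosh u$ with $u>0$, and set
$$A=\int_b^{x_0}M\sqrt\sigma\,dx,\qquad \mathcal C=\frac{\sqrt{2R}}{\pi^{3/2}|M'(x_0)|^{1/2}\sigma(x_0)^{5/4}},\qquad \Sigma=\Big(\frac{-\partial^2\log A}{\partial\log q_d\,\partial\log q_{d'}}\Big)_{d,d'\in D}.$$
Let $\chi=4^{-g}/\cosh u$ in the bipartite case and $\chi=1$ otherwise.

**Theorem 1.** Fix $\eta>0$. As $g\to\infty$, uniformly over all $\mathbf n$ with $\sum dn_d$ even, $\min_dn_d\ge\eta n$ and $v\ge\eta n$,
$$a_g(\mathbf n)\sim\chi\,\mathcal C\,\frac{\Gamma(2g-\frac52)\,A^{5/2-2g}\,\mathbf q^{-\mathbf n}}{\sqrt{\det(4\pi g\,\Sigma)}},$$
where $\mathbf q$ is the unique minimizer of $A^{-2g}\mathbf q^{-\mathbf n}$ on $\mathcal Q$.

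No lower bound on $g/n$ is required. The two classical special cases are completely explicit.

**Corollary 2.** Let $g\to\infty$ with $g\le(\frac12-\eta)n$. The number of rooted genus $g$ triangulations with $2n$ faces, and $4^g$ times the number of rooted genus $g$ maps with $n$ edges, are each asymptotic to
$$\frac{\gamma\sqrt n}{\pi^{3/2}\sqrt{u-A(u)/A'(u)}}\Big(\frac n\beta\Big)^{2g-3}e^{-2g}\lambda^{-n}.$$
Loops and multiple edges are allowed. Here $A(u)=\beta(u)-2u$, the number $u>0$ solves $2u/\beta(u)=1-2g/n$, and with $c=\cosh u$, $s=\sinh u$:

| | $\beta$ | $\lambda$ | $\gamma$ |
|---|---|---|---|
| triangulations | $\dfrac{2s(c^2+2)}{3c}$ | $\dfrac{c}{4(c^2+2)^{3/2}}$ | $\dfrac{3\sqrt c}{4s^{5/2}}$ |
| maps | $\dfrac{2sc(2c^2+1)}{4c^2-1}$ | $\dfrac{4c^2-1}{(4c^2+2)^2}$ | $\dfrac{\sqrt{4c^2-1}}{(2c)^{3/2}s^{5/2}}$ |

Let $F_g=\sum_{\mathbf n}a_g(\mathbf n)\mathbf q^{\mathbf n}$. Put $\nu=1$ in the odd case and $\nu=2$ otherwise.

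**Theorem 3.** For every $\mathbf q\in\mathcal Q$, we have $F_g\sim\frac\nu2\chi\,\mathcal C\,\Gamma(2g-\frac52)A^{5/2-2g}$.

For $\varepsilon=0$, in the odd and even cases, this is the leading large-order behaviour of the Hermitian one-matrix model predicted by Mariño, Schiappa and Weiss [23]. It is proved here for all polynomial potentials with positive subcritical weights. We do not treat unbounded degrees or the regime $v=o(n)$.

**Method.** The string equations give a recursion in the genus whose principal part has nonnegative Taylor coefficients in the vertex weight $t$. We construct an approximate solution with summable error and apply a comparison argument, in the spirit of the random walk arguments of [1, 10]. Two ideas are shared with the work of Wang et al. [26] on Weil–Petersson volumes. The constant is fixed at a Painlevé I endpoint, and coefficients are extracted with the help of a positive factor raised to a power proportional to $g$. We borrow the second idea from them.

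Apart from classical facts, we use one external result [18, 19]; see also [14, 15]. The formal solution $Y=z^{1/2}\sum_{g\ge0}p_gz^{-5g/2}$, $p_0=1$, of $Y^2-Y''/6=z$ satisfies
$$p_g\sim-\frac{3^{1/4}}{2\pi^{3/2}}\Big(\frac{8\sqrt3}5\Big)^{1/2-2g}\Gamma\big(2g-\tfrac12\big). \tag{2}$$

## 2. The string equations

Let $x_1,\dots,x_N$ be the eigenvalues of a GUE matrix with entries of variance $\hbar$, and let $t=N\hbar$. In the bipartite case, take instead the singular values of an $N\times N$ complex Gaussian matrix with entries of variance $2\hbar$, and let $t=2N\hbar$. Let $Z=\mathbb E\exp(\hbar^{-1}\sum f(x_i))$, viewed as a formal series in $\mathbf q$.

By Wick's formula [5, 21], for $g\ge1$ the coefficient of $\hbar^{2g}$ in $\hbar^2\log Z$ at $t=1$ is $F_g$. In the bipartite case it is $2^{2g-1}F_g$.

For $\varepsilon=1$ this uses the tight core decomposition [6, §3.1], which works in every positive genus. Deleting the pendant trees turns a face of degree $d$ into a face of degree $d'$ and one of $\frac{d'}d\binom d{(d-d')/2}$ forests. These numbers are also the coefficients of $x^d/d$, modulo constants, in the basis $-[y^{d'}]\log(1-xy+y^2)$. The claim follows from the multilinearity of cumulants.

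Put $V=x^2/2-f$. Let $J$ be the Jacobi matrix of the formal weight $e^{-V/\hbar}$, or of $|x|e^{-V/\hbar}$ in the bipartite case. Write $J_{ii}=S_i$ and $J_{i,i-1}=J_{i-1,i}=\sqrt{R_i}$. Integration by parts gives the string equations
$$R_i=i\hbar+\sqrt{R_i}\,f'(J)_{i,i-1},\qquad S_i=f'(J)_{ii}. \tag{3}$$
In the bipartite case, $i\hbar$ is replaced by $(i+1)\hbar$ for odd $i$.

Let $\mathcal N=\sum q_d\,\partial/\partial q_d$. The variance formula for orthogonal polynomial ensembles gives
$$T:=\hbar^2\mathcal N^2\log Z=\sum_{i<N\le j}f(J)_{ij}^2. \tag{4}$$
In the bipartite case the sum is over even $i,j$ with $i<2N\le j$.

Place $R_i$ at $t=i\hbar$ and $S_i$ at $t=(i+\frac12)\hbar$. In the bipartite case place $R_i$ at $(i+\frac12)\hbar$. Then (3) becomes a two-component system
$$U(t)=(t-\varepsilon)\mathbf s_0+\hbar\mathbf s_1+\Phi\big((U(t+j\hbar))_j\big), \tag{5}$$
where $\Phi$ is polynomial and $j$ runs over a finite subset of $\frac12\mathbb Z$. The notation is as follows.

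- In the odd case, $U=(R_i-\varepsilon,S_i)$ and $\mathbf s_0=(1,0)$. We put $\mathbf e_\pm=(\sqrt R,\pm1)$.
- Otherwise $S_i=0$, and the components of $U$ are $R_i-\varepsilon$ for even $i$ and for odd $i$. Then $\mathbf s_0=(1,1)$, and $\Phi$ commutes with exchanging the components. We put $\mathbf e_\pm=\sqrt R(1,\pm1)$.
- $\mathbf s_1=(-\frac12,\frac12)$ in the bipartite case, and $\mathbf s_1=0$ otherwise.

System (5) has a unique solution as a series in $\mathbf q$ with coefficients polynomial in $t,\hbar$. To any given order, it agrees with the Jacobi coefficients for large $i$. By (4), $T$ is a polynomial in $\mathbf q$ and finitely many $U(t+j\hbar)$.

**Lemma 4.** $\Phi$ has nonnegative coefficients and is invariant under $j\mapsto-j$. If $S\ge0$ and $R\ge\varepsilon$, then $f_k\ge0$ and $(f')_k\ge0$.

*Proof.* The invariance is clear from (3). Conjugate the bi-infinite version of $J$ to $Q=\mathsf E+S+(\varepsilon+r)\mathsf E^{-1}$, where $\mathsf E$ is the shift and $r_i=R_i-\varepsilon$. Then
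$$1-yQ+\varepsilon y^2=(1-y\mathsf E)(1-\varepsilon y\mathsf E^{-1})-y(S+r\mathsf E^{-1}).$$
The inverse of this operator has nonnegative coefficients, and $f'(Q)=\sum q_d[y^{d-1}](1-yQ+\varepsilon y^2)^{-1}$. For constant $r,S$, minus its logarithm also has nonnegative coefficients. ∎

Let $\Phi_j,\Phi_{ij},\dots$ be the derivatives of $\Phi$ with respect to its vector arguments, taken at a constant profile $(R,S)$. Put $P(p)=\sum_j\Phi_je^{jp}$.

**Lemma 5.** Let $x=S+2\sqrt R\cosh(p/2)$. The vectors $\mathbf e_\pm$ are eigenvectors of $P(p)$, and $P(p)\mathbf e_+=(1-M(x))\mathbf e_+$. The derivative of $T$ in the direction $(e^{jp}\mathbf e_+)_j$ is $\sqrt R\,M_f(x)^2$. In the bipartite case this is divided by $2\cosh(p/2)$.

*Proof.* Perturb the constant matrix $J$ by $\dot S_i=z^{2i+1}$ and $\dot R_i=\sqrt Rz^{2i}$. Then $\dot J$ maps the eigenvector $((\zeta/z)^i)_i$ of $J$ to $z(1+\frac12(\zeta+\zeta^{-1}))$ times the eigenvector $((\zeta z)^i)_i$. The variation of $h(J)$ does the same, multiplied by the divided difference of $h$ at the two eigenvalues. That divided difference is
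$$\sum_{k\ge1}\phi_k\frac{\zeta^k-\zeta^{-k}}{\zeta-\zeta^{-1}},\qquad\phi_k=h_k\frac{z^k-z^{-k}}{\sqrt R(z-z^{-1})}.$$
Extracting the coefficient of $\zeta^j$ shows that, for $j\ge0$, the variation of $h(J)_{i,i+j}$ is
$$z^{2i+j+1}\Big(\tfrac12\phi_j+\sum_{k>j}\phi_k\Big).$$

Take $z=e^{p/2}$. With $h=f'$ and $j=0,1$ we obtain the eigenvalue $\sum\phi_k=1-M(x)$. With $h=f$ we obtain
$$\dot T=2\sqrt Rz^{2N}\sum_j\phi_j\Big(\tfrac12\phi_j+\sum_{k>j}\phi_k\Big)=\sqrt Rz^{2N}M_f(x)^2.$$
In the odd case, $z\mapsto-z$ gives the eigenvector $\mathbf e_-$. In the other cases we average over $\pm z$, and $\mathbf e_-$ is an eigenvector by the exchange symmetry. In the bipartite case, summing over even $i$ only replaces the denominator $z-z^{-1}$ of the geometric sum by $z^2-z^{-2}$. ∎

## 3. The planar solution

Write $U=\sum\hbar^mU_m(t)$ and $T=\sum\hbar^mT_m(t)$. From now on $R$, $S$ and $r=R-\varepsilon$ refer to $U_0$, which solves (1). The quantities of Section 1 thereby become functions of $t\ge1$. All estimates are uniform for $\mathbf q\in\mathcal Q\cap\mathcal K$, where $\mathcal K$ is any compact subset of $(0,\infty)^D$. In particular, $\mathbf q$ may approach the boundary of $\mathcal Q$.

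Write (1) as $r=t-\varepsilon+\Phi_R$, $S=\Phi_S$, omitting the second equation outside the odd case. The expansion in Lemma 4 shows:

**(M)** $\Phi_S$ contains $q_dS^ir^j$ when $i+2j=d-1$, and $\Phi_R$ contains it when $i+2j=d$ and $j\ge1$. If $\varepsilon=1$, they also contain these monomials with $j$ lowered.

It follows that $r$ is bounded above and away from zero, and so is $S$ in the odd case. Moreover, $\Phi$ is nonlinear and $P=P(0)$ has positive entries. Its Perron eigenvalue is $1-M(b)$.

As $t$ increases from $1$, the solution increases analytically until this eigenvalue reaches $1$, at a finite point $t_c(\mathbf q)$. Put $\delta=t_c-t$. At $t_c$ the vector $\mathbf s_0$ is not in the image of $I-P$. Hence the solutions form an analytic curve tangent to $\mathbf e_+$, which we parametrize by $b$. Pairing with the left Perron vector gives
$$dt=\sqrt R\,M(b)\,db, \tag{6}$$
and $M(b)$ has negative derivative along the curve by nonlinearity. So $t_c$ is analytic in $\mathbf q$, and $U_0$ is analytic in $(\sqrt\delta,\mathbf q)$. This also holds at the boundary points of $\mathcal Q$ in $(0,\infty)^D$, where $t_c=1$.

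A **symbol of order $\alpha$** is a function $\delta^\alpha h(\delta^{1/4},\mathbf q)$, with $h$ real analytic near $\{0\le\delta\le t_c-1\}$, including at these boundary points. It is **positive** if $h>0$ on this set. A symbol is holomorphic and $O(\delta^\alpha)$ on a disc of radius $c\delta$ about each real $t\in[1,t_c)$.

Put
$$\omega=2u,\qquad\sigma_0=\sigma(x_0),\qquad\Theta=|M'(x_0)|^{-1/2}\sigma_0^{-1/4},\qquad G=(I-P)^{-1}.$$

**Lemma 6.**

1. $\partial_tA=-\omega$ and $\mathcal NA=-\sqrt{\sigma_0}\,M_f(x_0)$.
2. $M(b)$, $\omega$, $A$, $\Theta$, $M_f(x_0)$ and $G_{11}$ are positive symbols of orders $\frac12$, $\frac14$, $\frac54$, $-\frac18$, $0$ and $-\frac12$.
3. $G_{11}=1/(1-H)$, where $H$ and the entries of $G/G_{11}$ are series in $\mathbf q$ and $t-1$ with nonnegative coefficients. In the disc $|t-1|<t_c-1$ we have $|G|\le C|\delta|^{-1/2}$.

*Proof.* (1) The planar equations give $M\sqrt\sigma=V'(x)-2t/x+O(x^{-2})$ at infinity. A derivative of $M\sqrt\sigma$ with respect to a parameter is a polynomial divided by $\sqrt\sigma$, so it is determined by its expansion modulo $O(x^{-2})$. Therefore $\partial_t(M\sqrt\sigma)=-2/\sqrt\sigma$ and $\mathcal N(M\sqrt\sigma)=-(M_f\sqrt\sigma)'$. Integrate over $[b,x_0]$, noting that $M\sqrt\sigma$ vanishes at both ends.

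(2) By Lemma 4, $M'<0$ and $M_f>0$ on $[b,\infty)$, also at $t_c$. So $x_0$ exists and is unique, and $x_0-b$ has order $\frac12$, as $M(b)$ does. The other orders follow, using $A=\int_t^{t_c}\omega$.

(3) Lemma 5 implies $P_{11}=P_{22}$. Hence $H=P_{11}+P_{12}P_{21}/(1-P_{11})$, and the entries of $G/G_{11}$ are $1$ and $P_{ij}/(1-P_{11})$. For small $|\delta|$ the bound follows from (2). For the rest of the disc, $H(t_c)=1$ gives $\operatorname{Re}(1-H)\ge H'(1)\operatorname{Re}\delta\ge c|\delta|^2$. ∎

## 4. The recursion in the genus

Write $\partial=\partial_t$. The coefficient of $\hbar^m$ in $U(t+j\hbar)$ is $X^j_m=\sum_{l=0}^m\frac{j^l}{l!}\partial^lU_{m-l}$. Put $K_0=0$ and $K_l=G\sum_j\Phi_jj^l/l!$ for $l\ge1$. By reflection symmetry, $K_l=0$ for odd $l$. Expanding (5) about $U_0$ gives, for $m\ge1$,
$$U_m=\mathbf 1_{m=1}G\mathbf s_1+\sum_{l\le m}K_l\partial^lU_{m-l}+G\sum_{a\ge2}\frac1{a!}\sum_{\substack{j_1,\dots,j_a\\m_1+\dots+m_a=m,\ m_i\ge1}}\Phi_{j_1\dots j_a}(X^{j_1}_{m_1},\dots,X^{j_a}_{m_a}). \tag{7}$$
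For $m\ge3$, the terms with some $m_i=m-1$ sum to $\sum_lL_l\partial^lU_{m-1-l}$, where
$$L_l=G\sum_{i,j}\Phi_{ij}(X_1^i,\cdot)\,j^l/l!.$$
For large $m$ we define
$$(\mathcal LY)_m=\sum_{l\le\sqrt m}\big(K_l\partial^lY_{m-l}+L_l\partial^lY_{m-1-l}\big),\qquad E_m=U_m-(\mathcal LU)_m.$$

We define **majorants** $\bar U,\bar X,\bar L,\bar{\mathcal L},\bar E$ in the same way, replacing $\mathbf s_1$ by $|\mathbf s_1|$, and $j$ by $|j|$ in the formulas for $X^j_m$ and $L_l$. The matrices $K_l$ are left unchanged. Define $\bar T_m$ from the Taylor expansion of $T$ by using $\bar X$ and the absolute values of all coefficients.

Let $K(p)=\sum K_lp^l$, so that $I-K(p)=G(I-P(p))$. Define $L(p)$ and $\bar L(p)$ similarly. Split $L=L^{\rm odd}+L^{\rm ev}$ according to parity in $p$. Since $X_1^i=i\,\partial U_0+U_1$, reflection symmetry shows that these two parts come from $i\,\partial U_0$ and from $U_1$ respectively. Put
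$$\mathbf c_0=\frac{\nu\,\Theta}{\sqrt2\,\pi^{3/2}}\,\mathbf e_+,\qquad\mathcal D\mathbf c=K_p(\omega)\,\partial\mathbf c+\tfrac12(\partial\omega)K_{pp}(\omega)\mathbf c.$$

**Lemma 7.** We have $K(\omega)\mathbf c_0=\mathbf c_0$. There are symbols $\mathbf c_1,\mathbf c_2,\bar{\mathbf c}_1$ of order $-\frac{11}8$ and a positive symbol $\phi$ of order $0$ such that, with $\bar{\mathbf c}_0=\phi\mathbf c_0$ and all matrices evaluated at $p=\omega$,
$$(I-K)\mathbf c_1=(\mathcal D+L^{\rm odd})\mathbf c_0,\qquad(I-K)\mathbf c_2=L^{\rm ev}\mathbf c_0,\qquad(I-K)\bar{\mathbf c}_1=(\mathcal D+\bar L)\bar{\mathbf c}_0.$$

*Proof.* The matrix $I-K(\omega)$ kills $\mathbf e_+$. It multiplies $\mathbf e_-$ by a positive symbol of order $0$, because the non-Perron eigenvalues of $P$ and $P(\omega)$ are less than $1$, even at $t_c$. The right-hand sides have order $-\frac{11}8$. It therefore suffices to show that they are multiples of $\mathbf e_-$.

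For the second equation this follows from the exchange symmetry, since $U_1=G\mathbf s_1$ is a multiple of $\mathbf e_-$ and vanishes outside the bipartite case.

For the first equation, note that $I-K(\hbar\partial)-\hbar L^{\rm odd}(\hbar\partial)$ is $G$ times the linearization of (3) at the profile $U_0$, up to $O(\hbar^2)$. Outside the odd case we restrict it to vectors with equal components. Equations (3) prescribe the gradient of $\operatorname{tr}V(J)$ in the variables $(\log R_i,S_i)$. In these variables the linearization is therefore a symmetric operator, which we write as
$$\sum_j\mathcal H_j(t+j\hbar/2;\hbar)\,e^{j\hbar\partial}.$$
Symmetry gives $\mathcal H_j^{\mathsf T}=\mathcal H_{-j}$, and reflection gives $\mathcal H_j(t;-\hbar)=\mathcal H_{-j}(t;\hbar)$. So the coefficient of $\hbar^0$ in $\mathcal H_j$ is a symmetric matrix, and that of $\hbar^1$ is antisymmetric.

Let $\mathcal H(t,p)=\sum\mathcal H_j(t;0)e^{jp}$, and let $\mathbf w$ represent $\mathbf c_0$ in these variables. Apply the operator to $\mathbf we^{-A/\hbar}$ and pair the term of order $\hbar$ with $\mathbf w$. The result is
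$$\tfrac12\frac d{dt}\big(\mathbf w^{\mathsf T}\mathcal H_p(t,\omega)\mathbf w\big).$$
By Lemma 5, $\mathbf w^{\mathsf T}\mathcal H\mathbf w$ is a constant times $\Theta^2M(S+2\sqrt R\cosh(p/2))$. The $p$-derivative of this last expression at $\omega$ is $-\frac12$. Hence the pairing vanishes, as required.

For the third equation, let $\ell$ be the linear form with $\ell\mathbf e_+=1$ and $\ell\mathbf e_-=0$. The condition is
$$\frac{\partial\phi}\phi=-\frac{\ell(\bar L-L)\mathbf e_+}{\ell K_p\mathbf e_+}.$$
The numerator has order $-1$, and the denominator is positive of order $-\frac14$. The quotient has order $-\frac34$, so it is integrable at $\delta=0$. ∎

**Lemma 8.** For $m\ge1$, $U_m$ and $\bar U_m$ are symbols of order $\frac12-\frac{5m}4$. For odd $m$ the leading coefficient of $U_m$ vanishes. For even $m$,
$$U_m\sim\tau_m\,\Gamma(m-\tfrac12)A^{1/2-m}\mathbf c_0\qquad(\delta\to0),$$
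where the $\tau_m$ are absolute constants tending to $1$.

*Proof.* The orders follow from (7) by induction. Give weights $1$ and $\frac54$ to $\delta$ and $\hbar$. At weight $\frac12$, equation (5) says that $U-U_0(t_c)$ has leading part $y\,\mathbf e_+(t_c)$, with $y=\sum\hbar^my_m$. At weight $1$, pairing with the left Perron vector at $t_c$ gives
$$\alpha y^2+\beta\hbar^2y''=\delta,\qquad\alpha,\beta>0,\qquad y_0<0.$$
Hence $y_m=0$ for odd $m$. The condition that $P(\omega)$ has Perron eigenvalue $1$ gives $\beta\omega^2\sim2\alpha|y_0|$, and $A\sim\frac45\delta\omega$. The rescaling to $Y^2-Y''/6=z$ therefore sends the leading term of $A/\hbar$ to $\frac{8\sqrt3}5z^{5/4}$. By (2),
$$y_m\sim\tau_m\frac{\sqrt{6/5}}{\pi^{3/2}}\,\Gamma(m-\tfrac12)\,|y_0|\,A^{-m},\qquad\tau_m\to1.$$

Let $b_c=b(t_c)$. Then $|y_0|\sim\nu(b_c-b)/2$. The integral defining $A$ gives $A\sim\frac4{15}\Theta^{-2}(x_0-b)^2$. On the other hand, (6) and $A\sim\frac45\delta\omega$ give $A\sim\frac25\Theta^{-2}(x_0-b)(b_c-b)$. Hence $b_c-b\sim\sqrt{5/3}\,\Theta A^{1/2}$, which proves the formula. ∎

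## 5. Estimates for Taylor coefficients

Fix a base point $t_*\in[1,t_c)$, and put $s=t-t_*$ and $\delta_*=t_c-t_*$. Write $Y[k]$ for the coefficient of $s^k$ in $Y$. We identify sequences with formal series, and inequalities between them are coefficientwise and componentwise. Each majorant dominates its unbarred version in this sense. **All constants are uniform in $t_*$.**

The saddle point equation for $A^{-\mu}s^{-k}$ involves $\psi(s)=s\omega/A$. We claim that
$$\psi\asymp s/\delta,\qquad s\psi'/\psi\asymp\delta_*/\delta\qquad(0<s<\delta_*). \tag{8}$$
Only the lower bound for $s\psi'/\psi=1+s(\omega'/\omega+\omega/A)$ needs proof. For small $\delta$ the bracket is $(1+o(1))/\delta$. By compactness it remains to prove positivity for each $s>0$.

The entries of $P(p)$ are nonnegative combinations of the functions $s^ke^{jp}$. By Kingman's theorem [20], its Perron eigenvalue is log-convex in $(\log s,p)$. This eigenvalue is at most $1$ exactly when $|p|\le\omega$, so $\omega$ is concave in $\log s$. Thus $s\omega$ is log-concave in $\log s$. Suppose its logarithmic derivative in this variable is $-\lambda<0$. Then $A=\int_s^{\delta_*}s\omega\,d\log s<s\omega/\lambda$, so $s\psi'/\psi=\psi-\lambda>0$. If that derivative is nonnegative, positivity is immediate. This proves (8).

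For real $\mu\ge\frac12$ and $k\ge0$, let $\rho=\rho_{\mu,k}$ solve $\psi(\rho)=k/\mu$. It minimizes $A(s)^{-\mu}s^{-k}$. Put
$$\Delta=\Delta_{\mu,k}=\frac{\delta_*\mu}{\mu+k},\qquad w_\mu[k]=\frac{\Gamma(\mu)\,A(\rho)^{-\mu}\rho^{-k}}{\sqrt{(1+k)(1+k/\mu)}},\qquad W_m=\Delta^{-1/8}w_{m-1/2}.$$
By (8), $\delta_*-\rho\asymp\Delta$, $\rho\asymp\delta_*k/(\mu+k)$ and $\partial\log\rho/\partial\log k\asymp\mu/(\mu+k)$.

**Lemma 9.**

1. $w_{\mu+1}\asymp\mu\Delta^{-5/4}w_\mu$ and $\partial w_\mu\asymp\mu\Delta^{-1}w_\mu$. Consequently $W_{m-1}\asymp m^{-1}\Delta^{5/4}W_m$, and $\partial^lW_{m-l}\le(C\Delta^{1/4})^lW_m$ for $l<m$.
2. Let $\mu$ be large, $c\mu\le\mu'\le\mu$, $|\beta|\le2$ and $0\le j\le k$. With $\rho$ and $\Delta$ taken at $(\mu,k)$,
$$\Delta_{\mu',k-j}^\beta\,w_{\mu'}[k-j]\le C\rho^j\,\frac{\Gamma(\mu')}{\Gamma(\mu)}A(\rho)^{\mu-\mu'}\Delta^\beta w_\mu[k].$$

*Proof.* The logarithm of $\min_sA^{-\mu}s^{-k}$ has partial derivatives $-\log A(\rho)$ and $-\log\rho$ in $\mu$ and $k$. Integrating them gives the first two estimates. To iterate these, use $\Delta_{\mu-1,k+1}\le\Delta_{\mu,k}$.

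For (2), put $k'=k\mu'/\mu$, so that $\rho=\rho_{\mu',k'}$. If $k-j\ge k'$, use minimality; the remaining factors are comparable because $k-j\asymp k$. For $\kappa\le k'$, the logarithmic derivative in $\kappa$ of $\Delta_{\mu',\kappa}^\beta w_{\mu'}[\kappa]\rho^\kappa$ is
$$\log(\rho/\rho_{\mu',\kappa})+O\big(1/(1+\kappa)\big).$$
The first term is nonnegative. For $\kappa\le k'/2$ it is at least $c\mu/(\mu+\kappa)$, so it dominates the second once $\kappa$ exceeds a constant. On the remaining intervals the second term has bounded integral. The function is thus at most $C$ times its value at $k'$. ∎

Taking $\mu'=\mu$ shows that multiplying $\Delta^\beta w_\mu$ by a nonnegative series $K$ costs at most a factor $CK(\rho)$.

Next we compare with the solution at fixed $m$. For fixed $m$ we have $W_m[k]\asymp\delta_*^{-k}\Delta^{1/2-5m/4}/(1+k)$. By Lemmas 6 and 8, $|\bar U_m|\le C_m|\delta|^{1/2-5m/4}$ in the disc $|s|<\delta_*$. Cauchy's formula on $|s|=\delta_*(k+1)/(k+2)$ then gives
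$$\bar U_m\le C_mW_m\quad(m\ge1),\qquad\partial U_0\le CW_1. \tag{9}$$
For $\bar U_1$ and $\partial U_0$, which have order $-\frac12$, apply the formula to their derivatives.

The function $A$ need not be analytic in the whole disc, so we extract coefficients along arcs. Fix a small $\eta_0>0$. Let $\gamma_{\mu,k}$ be the part of the circle $|s|=\rho$ on which $|s-\rho|\le\eta_0(\delta_*-\rho)$. For $k=0$ take any small circle about $0$. Define
$$\langle\mathbf c\rangle_\mu[k]=\frac{\Gamma(\mu)}{2\pi i}\int_{\gamma_{\mu,k}}\mathbf c\,A^{-\mu}\frac{ds}{s^{k+1}}.$$

**Lemma 10.** If $\mathbf c$ is a symbol of order $\gamma$, then $|\langle\mathbf c\rangle_\mu|\le C\Delta^\gamma w_\mu$. The same bound holds with absolute values inside the integral. If $\mathbf c$ is positive and $\mu$ is large, then $\langle\mathbf c\rangle_\mu\asymp\Delta^\gamma w_\mu$.

*Proof.* Expand $\log A$ to second order in $s-\rho$, with remainder $O(|s-\rho|^3/\Delta^3)$. By (8), on the arc,
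$$\mu\log\big|A(\rho e^{i\theta})/A(\rho)\big|=(1+O(\eta_0))\,\mu\rho\psi'(\rho)\,(1-\cos\theta), \tag{10}$$
and $\mu\rho\psi'(\rho)\asymp k(1+k/\mu)$. This gives the upper bound.

For the lower bound, argue along sequences with $\mu\to\infty$. If $k$ is constant, the arc is eventually a circle, and $(A(\rho)/A(\rho e^{i\theta}))^\mu\to\exp(k(e^{i\theta}-1))$. The normalized integral then tends to $e^{-k}k^k/k!>0$. If $k\to\infty$, rescale $\theta$ by $(k(1+k/\mu))^{-1/2}$. The cubic term of the phase is $O((1/k+1/\mu)^{1/2})$. Dominated convergence gives a positive Gaussian integral. ∎

**Lemma 11.** Let $K$ be coefficientwise dominated by a nonnegative series whose values for real $t$ are $O(\delta^\alpha)$. Let $\mathbf c$ be a symbol of order $\gamma\in[-\frac32,0]$. For large $\mu$ and $l\le2\sqrt\mu$,
$$K\,\partial^l\langle\mathbf c\rangle_{\mu-l}=\langle K\omega^l\mathbf c\rangle_\mu+\Big\langle K\big(l\omega^{l-1}\partial\mathbf c+\tbinom l2\omega^{l-2}(\partial\omega)\mathbf c\big)\Big\rangle_{\mu-1}+O\big(C^l\mu^{-2}\Delta^{\alpha+\gamma+\min(l,2)/4}w_\mu\big).$$

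*Proof.* The $k$-th coefficient on the left is $\sum_jK[j]\,(\partial^l\langle\mathbf c\rangle_{\mu-l})[k-j]$. Put $j_0=(\mu+k)/\sqrt\mu$. Evaluating the dominating series at $(\rho+\delta_*)/2$ gives
$$\sum_{j>j_0}|K[j]|\rho^j\le Ce^{-c\sqrt\mu}\Delta^\alpha. \tag{11}$$
By Lemmas 9 and 10, the terms with $j>j_0$ can be absorbed into the error.

For $j\le j_0$, the radii of $\gamma_{\mu-l,k-j+l}$ and $\gamma_{\mu,k}$ differ by $O(\Delta/\sqrt\mu)$. Replace the first contour by the second, and integrate by parts $l$ times. If $\rho\le\eta_0(\delta_*-\rho)/4$, both contours are circles and these operations are exact.

Otherwise $k\ge c\mu$. Regard a complete circle as an arc with both ends on the negative axis. The endpoints of the two contours are then at distance $o(\Delta)$. By (10), $|A|^{-\mu}$ at the endpoints of $\gamma_{\mu,k}$ is at most $e^{-c\mu}A(\rho)^{-\mu}$. The power factors in the integrand have logarithmic derivative $O(\mu/\Delta)$, so they change by $e^{o(\mu)}$ along the connecting segments. These segments and the boundary terms therefore contribute $O(C^le^{-c\mu}\rho^j\Delta^{\gamma+l/4}w_\mu[k])$, with a smaller $c$.

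Now sum over $j$ and restore the tail using (11). Up to the stated error we obtain
$$\frac{\Gamma(\mu-l)}{2\pi i}\int_{\gamma_{\mu,k}}K\,\partial^l(\mathbf cA^{l-\mu})\frac{ds}{s^{k+1}}.$$
Write $(\omega+\hbar\partial)^l\mathbf c=\sum_i\hbar^i\mathbf c_{l,i}$. Since $\partial A=-\omega$,
$$\Gamma(\mu-l)\,\partial^l(\mathbf cA^{l-\mu})=\sum_{i=0}^l\Gamma(\mu-i)A^{i-\mu}\mathbf c_{l,i}.$$
Cauchy's estimates give $|\mathbf c_{l,i}|\le C^ll^i\Delta^{\gamma+l/4-5i/4}$ on the arc. By Lemma 10, the $i$-th term contributes at most $C^l(Cl/\mu)^i\Delta^{\alpha+\gamma+l/4}w_\mu[k]$. So the terms with $i\ge2$ are absorbed into the error. The terms $i=0,1$ are the displayed ones, after moving the contour for $i=1$ to $\gamma_{\mu-1,k}$ as above. ∎

## 6. The comparison argument

For large $m$ define
$$B_m=\langle\bar{\mathbf c}_0\rangle_{m-1/2}+\langle\bar{\mathbf c}_1\rangle_{m-3/2},\qquad\Omega_m=\begin{cases}\langle\mathbf c_0\rangle_{m-1/2}+\langle\mathbf c_1\rangle_{m-3/2},&m\text{ even},\\\langle\mathbf c_2\rangle_{m-3/2},&m\text{ odd}.\end{cases}$$
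The terms with index $m-\frac32$ are $O(W_m/m)$. So both components of $B_m$ are $\asymp W_m$.

The matrices $K_l$ are dominated by $C^l/l!$ times a fixed nonnegative series of order $-\frac12$, and they vanish for $l<2$. The matrices $L_l$ and $\bar L_l$ are dominated in the same way, with order $-1$. Apply Lemma 11 and sum over $l$. By Lemma 7 the leading and first-order terms cancel, so
$$(\mathcal L\Omega)_m=\Omega_m+O(m^{-2}W_m),\qquad(\bar{\mathcal L}B)_m\le(1+Cm^{-2})B_m. \tag{12}$$
The second estimate also holds for the shifted sequence $(B_{m-1})_m$, because $K_l$ and $\bar L_l$ do not depend on $m$.

**Proposition 12.** We have $\bar U_m\le CW_m$ and $U_m-\Omega_m=o(W_m)$ as $m\to\infty$, uniformly in $k$, $t_*$ and $\mathbf q$.

*Proof.* **The upper bound.** Let $\kappa_m$ be the best constant in $\bar U_m\le\kappa_mW_m$, over all $k$, $t_*$ and $\mathbf q$. It is finite by (9). Suppose that $\kappa_i\le K\lambda^i$ for $i\le m$, where $\lambda\ge1$ and $K\lambda\ge1$. Then Lemma 9(1) gives $\bar X^j_m\le CK\lambda^mW_m$. Since the base point is arbitrary, the case $k=0$ also bounds the *values*:
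$$\bar X_m^j(t)\le CK\lambda^m\,\Gamma(m-\tfrac12)A(t)^{2/5-m}\qquad(1\le t<t_c).$$

Consider a product in the majorant of (7), with largest index $m_1=m-i$. Let $a_0=\deg\Phi$, so that $i\le(1-1/a_0)m$. Apply Lemma 9(2) to the largest factor. Bound all the other factors by their values at $\rho$, using $G\le CA^{-2/5}$. Apart from the constants $K\lambda^{m_j}$, the product is at most
$$C\,\frac{\prod_j\Gamma(m_j-\frac12)}{\Gamma(m-\frac12)}\,W_m.$$
For fixed $i$, these ratios sum to at most $C\binom mi^{-1}$. Since $\binom mi\ge(m/i)^i$, there is $\eta_1>0$ such that
$$\sum_{2\le i\le(1-1/a_0)m}(1+\eta_1)^i\binom mi^{-1}=O(m^{-2}). \tag{13}$$
By Lemma 9, the terms with $K_l$ and $\bar L_l$ are at most $C^{l+1}W_m/l!$, again apart from the constants $K\lambda^{m_j}$. In particular, those with $l>\sqrt m$ are negligible.

These estimates first give $\kappa_m\le\lambda^{m-1/2}$ for a large $\lambda$, by induction, because every term on the right of (7) gains at least a factor $\lambda^{-1/2}$. So $\lambda_0=\limsup\kappa_m^{1/m}$ is finite.

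Put $\lambda_1=\max(1,\lambda_0/(1+\eta_1/2))$. Then $\kappa_i=O(((1+\eta_1)\lambda_1)^i)$. Use this bound for every factor except the largest. Let $z_m\ge1$ be the running maximum of $\lambda_1^{-i}\sup(\bar U_i/B_i)$ over large $i\le m$. By (12) and (13),
$$z_m\le(1+Cm^{-2})\,z_{m-1}.$$
Hence $\kappa_m=O(\lambda_1^m)$, so $\lambda_0\le\lambda_1$. This forces $\lambda_1=1$. Thus $\kappa_m$ is bounded, and (13) gives $|E_m|\le\bar E_m\le Cm^{-2}W_m$.

**Matching at the critical point.** Let $Y_m=U_m-\Omega_m$. We claim that
$$\lim_{m\to\infty}\ \limsup_{\Delta\to0}\ |Y_m[k]|/W_m[k]=0, \tag{14}$$
where the inner limit is over all $k$, $t_*$ and $\mathbf q$.

By the Cauchy estimate used for (9), replacing $U_m$ by its leading term at $t_c$ costs $O_m(\Delta^{1/4})W_m$. For odd $m$ that term vanishes, and $\Omega_m=O(W_m/m)$. For even $m$ it is a constant vector times $\delta^{1/2-5m/4}$. Take its Cauchy integral over $|s|=\rho$.

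On the arc $\gamma_{m-1/2,k}$, Lemmas 8 and 10 show that the integral differs from $\Omega_m[k]$ by at most $C(|\tau_m-1|+1/m+o(1))W_m[k]$ as $\Delta\to0$. On the rest of the circle, the inequality $|\delta_*-s|^2\ge(\delta_*-\rho)^2+|s-\rho|^2$ shows that the contribution is $O(e^{-cm})W_m[k]$. This proves (14).

**Propagation.** Recall that $B_{m-1}\asymp m^{-1}\Delta^{5/4}W_m$ and $|Y_m|\le CW_m$. Given $\theta>0$, statement (14) therefore provides a large $m_0\ge1/\theta$ and a constant $K$ such that
$$|Y_m|\le\theta B_m+KB_{m-1}\qquad(m_0/2\le m\le m_0).$$
For $m>m_0$ we have $|Y_m|\le(\bar{\mathcal L}|Y|)_m+Cm^{-2}W_m$. The operator $\bar{\mathcal L}$ is nonnegative, and $\sum_{m>m_0}m^{-2}\le\theta$. Induction using (12) gives
$$|Y_m|\le C(\theta B_m+KB_{m-1})\qquad(m>m_0),$$
with $C$ independent of $\theta$ and $K$. Since $B_{m-1}=O(W_m/m)$ and $\theta$ is arbitrary, $Y_m=o(W_m)$. ∎

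Now take $t_*=1$ and $m=2g$. Apply Proposition 12 to each term of $X^j_m$. The terms are dominated by $C^{l+1}W_m/l!$, and those with odd $l$ are $o(W_m)$. Hence
$$X_m^j(1)=\cosh(j\omega)\,\Gamma(m-\tfrac12)A^{1/2-m}\mathbf c_0+o(W_m[0]).$$
In the Taylor expansion of $T$, the terms nonlinear in $X$ contribute $O(W_m[0]/m)$, by the product estimate above. Lemma 5 evaluates the linear terms. Uniformly on $\mathcal Q\cap\mathcal K$ we obtain
$$\mathcal N^2F_g\sim\frac\nu2\,\chi\,\mathcal C\,\sigma_0M_f(x_0)^2\,\Gamma(2g-\tfrac12)A^{1/2-2g},\qquad\bar T_{2g}(1)\asymp T_{2g}(1). \tag{15}$$

## 7. Extraction of coefficients

From now on $t=1$.

### A positive factor

We have $\partial U_0=G\mathbf s_0$ and $\partial G=G(\partial P)G$. So (7) expresses $X_m^j$ as a polynomial in $\mathbf q$, $U_0$ and the entries of $G$. By induction, every monomial has degree at least $m$ in $G$. The same holds for $T_m$, and the polynomial for $\bar T_m$ dominates that for $T_m$.

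By Lemma 6(3), $\bar T_m/G_{11}^m$ is therefore a nonnegative series in $\mathbf q$ dominating $T_m/G_{11}^m$. With (15), this gives
$$\frac{|T_{2g}(\mathbf qe^{i\theta})|}{T_{2g}(\mathbf q)}\le C\varphi(\theta)^{2g},\qquad\varphi(\theta)=\frac{|G_{11}(\mathbf qe^{i\theta})|}{G_{11}(\mathbf q)},\qquad\theta\in\mathbb R^D. \tag{16}$$
Nonnegative series are log-convex in $\log\mathbf q$. Letting $g\to\infty$, we see that $-\log A-\log G_{11}$ is convex on the convex set $\log\mathcal Q$.

**Lemma 13.** The exponents of the monomials of $H$ generate the lattice $\{\mathbf n\in\mathbb Z^D:\sum dn_d\text{ even}\}$, which has index $2/\nu$. Consequently $\Sigma$ is positive definite. At a boundary point of $\mathcal Q$, the function $t_c$ of $\log\mathbf q$ has nonzero differential, and its Hessian is negative definite on the kernel of that differential.

*Proof.* Suppose that weights $\theta_d,\theta_r,\theta_S$, in $\mathbb R$ or in $\mathbb R/2\pi\mathbb Z$, make the planar equations at $t=1$ homogeneous. Then $\theta_r=0$. This follows from the constant term if $\varepsilon=0$, and from lowering $j$ in (M) if $\varepsilon=1$. In the odd case (M) now gives $2\theta_S=0$ and $\theta_d=d\theta_S$. In the other cases it gives $\theta_d=0$.

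As a nonnegative series in $\mathbf q,r,S$, the function $H$ involves $r$, and also $S$ in the odd case. If a character is trivial on all monomials of $H(\mathbf q)$, it is therefore constant on those of $r$ and on those of $S$. The planar equations are then homogeneous. So the character is trivial or equal to $(-1)^{\sum dn_d}$. The latter does fix $H$, by the symmetry $x\mapsto-x$. This identifies the lattice. It follows that $\log G_{11}$ has positive definite Hessian, and hence so does $-\log A$.

Pairing the differentiated planar equations with the left Perron vector gives $\partial t_c/\partial q_d<0$. Now move $\log\mathbf q$ along a line in the kernel of $dt_c$, and follow the critical solution. Write the equations as
$$1=\frac{t_c-1}r+\frac{1-\varepsilon+\Phi_R}r,\qquad1=\frac{\Phi_S}S.$$
Differentiate twice, and combine the equations using the left Perron vector. This eliminates $(\log r)''$ and $(\log S)''$. What remains expresses $-t_c''$ as a positive combination of the squared logarithmic derivatives of the monomials. These all vanish only if the equations are homogeneous for real weights, which forces the direction to be zero. ∎

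### The saddle point

Put $y=\max(S,\sqrt Re^u)\ge1$. The identity $M_{f'}(x_0)=1$ and Lemma 4 give $q_d(\sqrt Re^u)^{d-2}\le1$ for $d\ge2$. In the odd case we also have $q_dS^{d-1}\le S$. Hence $q_dy^{d-2}\le1$ for all $d\in D$. Moreover $A\le x_0^2/2\le5y^2$. By Euler's formula,
$$\log(A^{-2g}\mathbf q^{-\mathbf n})\ge-2g\log5+2(v-2)\log y+\sum_dn_d\,\big|\log(q_dy^{d-2})\big|.$$
At any fixed point of $\mathcal Q$ the left side is $O(n)$. Under the hypotheses of Theorem 1, the corresponding sublevel set therefore lies in a compact set $\mathcal K\subset(0,\infty)^D$ depending only on $D$ and $\eta$. Since $A$ vanishes on the boundary of $\mathcal Q$, a minimizer exists. It is unique by strict convexity. By Lemma 6(1) it satisfies
$$n_d=-2g\,\frac{\partial\log A}{\partial\log q_d},\qquad n=\frac{2g\sqrt{\sigma_0}\,M_f(x_0)}A. \tag{17}$$

### Proof of Theorem 1

Let $\mathbf X$ be the random exponent whose law is given by the terms of the series $\mathcal N^2F_g$ at the minimizer $\mathbf q$. We show that
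$$\mathbb P(\mathbf X=\mathbf n)\sim\frac{2/\nu}{\sqrt{\det(4\pi g\Sigma)}}. \tag{18}$$
It suffices to do so along sequences for which $\mathbf q$ converges. We choose a linear rescaling $\Lambda$ as follows.

If the limit lies in $\mathcal Q$, take $\Lambda=I$. Otherwise $\delta=t_c-1\to0$. In that case let $\Lambda$ scale a direction transverse to $\ker dt_c$ by $\delta$, and the kernel by $\sqrt\delta$. By Lemma 13 and Taylor's formula, we can choose a uniformly nondegenerate basis such that, for complex $\xi$ with $\Lambda\xi$ small,
$$\frac{\delta(\mathbf qe^{\Lambda\xi})}{\delta(\mathbf q)}=Q(\xi)+O\Big(|\Lambda\xi|\big(|\xi_1|+\textstyle\sum_{j\ge2}|\xi_j|^2\big)\Big),\qquad Q(\xi)=1-\xi_1-\tfrac12\sum_{j\ge2}\xi_j^2. \tag{19}$$
The corresponding ratios for $A$ and $G_{11}$ converge to $Q^{5/4}$ and $Q^{-1/2}$ on a complex neighbourhood of $0$.

In both cases $\Lambda^{\mathsf T}\Sigma\Lambda$ has a positive definite limit $\Sigma_\infty$. Apply (15) at $\mathbf qe^{\Lambda\xi/\sqrt{2g}}$ for real $\xi$, and use (17). The moment generating function of $\Lambda^{\mathsf T}(\mathbf X-\mathbf n)/\sqrt{2g}$ converges to $\exp(\frac12\xi^{\mathsf T}\Sigma_\infty\xi)$. Hence the characteristic functions converge as well.

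To apply Fourier inversion we need a dominating function. We claim that
$$\varphi(\Lambda\xi)\le(1+|\xi|^2)^{-c} \tag{20}$$
for $\Lambda\xi$ in a fundamental domain of the dual lattice centred at $0$. For a limit in $\mathcal Q$ this follows from Lemma 13 and compactness. For a boundary limit there are three regions.

- For $|\xi|\le\xi_0$, with $\xi_0$ small, the function $\log\varphi(\Lambda\xi)$ has zero value and gradient at $0$. It converges in $C^2$ to $-\frac12\log|Q(i\xi)|$, whose Hessian at $0$ is negative definite.
- For $|\xi|\ge\xi_0$ and $|\Lambda\xi|\le\theta_0$, formula (19) and Lemma 6(2) give $\varphi(\Lambda\xi)\le(1+O(\theta_0^{1/4})+o(1))|Q(i\xi)|^{-1/2}$. Since $|Q(i\xi)|^2\ge1+|\xi|^2$, this suffices when $\theta_0$ is small.
- For $|\Lambda\xi|\ge\theta_0$, Lemma 13 gives $\operatorname{Re}(1-H(\mathbf qe^{i\Lambda\xi}))\ge c$. So $\varphi\le C\sqrt\delta$, while $|\xi|\le C/\delta$.

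By (16) and (20), the rescaled characteristic functions are bounded by $C(1+|\xi|^2/2g)^{-2gc}$. This bound decreases in $g$ and is integrable for large $g$. Fourier inversion on a lattice of index $2/\nu$ now gives (18).

Finally, $n^2a_g(\mathbf n)\mathbf q^{\mathbf n}=\mathbb P(\mathbf X=\mathbf n)\,\mathcal N^2F_g$. Substitute (15), (17) and (18), and use $\Gamma(2g-\frac12)\sim(2g)^2\Gamma(2g-\frac52)$. ∎

### Proof of Theorem 3

Fix $\mathbf q\in\mathcal Q$, define $\mathbf X$ as above, and put $|\mathbf X|=\sum X_d$. By (15), $|\mathbf X|/2g$ converges in probability to $-\mathcal NA/A=\sqrt{\sigma_0}M_f(x_0)/A$. Euler's formula gives $|\mathbf X|\ge cg$. Apply bounded convergence to $F_g=\mathcal N^2F_g\cdot\mathbb E|\mathbf X|^{-2}$. ∎

### Proof of Corollary 2

Take $\varepsilon=0$ and $D=\{d\}$. For triangulations, $d=3$, and the planar equations together with $M(x_0)=0$ give
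$$R^2=1+2/c^2,\qquad q_3^2=\lambda,\qquad M=q_3(x_0-x).$$
By Tutte's bijection, rooted maps with $n$ edges correspond to rooted bipartite quadrangulations with $n$ faces and the same genus. For $d=4$,
$$R=\frac{4c^2+2}{4c^2-1},\qquad q_4=\lambda,\qquad M=q_4(x_0^2-x^2).$$
In both cases integration gives $A=\beta-2u$, and differentiation gives $(d/2-1)\mathcal NA=-\beta$. The size parameter of the corollary is $n=(d/2-1)n_d$. So the saddle equation is $2g/A=n/\beta$, and
$$\Sigma=\frac{2\beta\,(u-A/A')}{(d/2-1)^2A^2}.$$
Insert these values in Theorem 1, multiply by the number of rootings ($6n$ or $4n$), and apply Stirling's formula. ∎
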